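# An Atiyah–Floer theorem for the pillowcase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with mod 2 coefficients, the reduced singular instanton homology of a knot in $S^3$ is a Lagrangian Floer homology of traceless character varieties in the pillowcase. The perturbed character variety of a Conway tangle with an earring always carries a bounding cochain. The resulting object of the Fukaya category is a tangle invariant, and these invariants satisfy a gluing formula along arbitrary Conway spheres.

## 1. Introduction

Coefficients are in $\mathbb F=\mathbb Z/2$. A *tangle* is a four-ended tangle in the 3-ball. Two tangles glue to a link $\bar T\cup T'\subset S^3$, where the bar denotes the mirror image. We write $T^\natural$ for $T$ with a Kronheimer–Mrowka earring near one fixed endpoint, and $I^\natural$ for reduced singular instanton homology [KM].

The traceless character variety of the four-punctured sphere is the pillowcase $P=\mathbb R^2/((2\pi\mathbb Z)^2\rtimes\pm1)$, with coordinates $(\gamma,\theta)$. Let $P^*$ be the complement of its four corners, which we call *punctures*. Call a holonomy perturbation $\pi$ *regular* if the perturbed character variety $R^\natural_\pi(T)$ is a transversely cut out closed 1-manifold that immerses in $P^*$ with only transverse double points.

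### Previous results

Hedden, Herald and Kirk [HHK1] showed that intersections of such curves generate the instanton complex. They asked whether the differential can also be seen in the pillowcase.

* They defined a pillowcase Floer homology and matched it with $I^\natural$ for two-bridge knots and some torus knots [HHK2]. Wuebben extended this to further families, including the $(-2,3,n)$ pretzel knots [Wu]. These results compute the two sides separately.
* Herald and Kirk [HK, Corollary D] proved that, for tangles without closed components, arbitrarily small perturbations make $R^\natural_\pi(T)$ an immersed 1-manifold in $P^*$. (A further generic perturbation makes the double points transverse.) They left unobstructedness open.
* Cazassus, Herald, Kirk and Kotelskiy showed that the uncorrected bigon count can be wrong. They conjectured that the curves carry bounding cochains which make them tangle invariants and which recover $I^\natural$ [CHKK, Conjecture D]. See also Smith [Sm].
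* Daemi, Fukaya and Lipyanskiy proved an Atiyah–Floer theorem for admissible bundles without singularities [DFL]. Its singular analogue is stated as a conjecture in [DS].

### The new result

Let $\mathcal W$ be the wrapped Fukaya category of $P^*$. As in [CHKK], we regard a curve with a bounding cochain as an object of $\mathcal W$, and $HF$ denotes the homology of a morphism complex in $\mathcal W$.

**Theorem.** *For every tangle $T$ and every regular perturbation $\pi$, the curve $R^\natural_\pi(T)$ carries a bounding cochain $\beta$ with the following properties.*

1. *The isomorphism class of $\mathcal L(T)=(R^\natural_\pi(T),\beta)$ in $\mathcal W$ is independent of $\pi$ and is an invariant of $T$.*
2. *For every rational tangle $Q$, with character variety the straight arc $R(Q)$,*
$$I^\natural(\bar T\cup Q)\cong HF(\mathcal L(T),R(Q)).$$
3. *For any two tangles,*
$$I^\natural(\bar T\cup T')^{\oplus2}\cong HF(\mathcal L(T),\mathcal L(T')).$$
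4. *For every tangle $T'$ there is an object $X(T')$ of $\mathcal W$ such that, for all $T$,*
$$I^\natural(\bar T\cup T')\cong HF(\mathcal L(T),X(T')).$$

Part 2 applies to every knot. Part 3 applies to every Conway sphere; the doubling comes from the second earring.

**What is not proved.** The isomorphisms are ungraded and mod 2. For non-rational $T'$ we do not identify $X(T')$ with a bounding cochain on the earring-free variety $R_\pi(T')$. That clause of Conjecture D remains open. The cochain $\beta$ is built from instanton counts, and we give no rule for reading it off the curve alone.

### Method

We do not compare instantons with holomorphic discs. Section 3 uses skein exact triangles to build a functor from $\mathcal W$ to instanton modules, and proves the gluing formulas. Section 4 sweeps the pillowcase by perturbed rational tangles and follows the Chern–Simons filtration. The key point is that the energy of the skein triangle equals the area of a triangle in the pillowcase, which can be made arbitrarily small. Section 5 converts the resulting handle slides into a bounding cochain.

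Several ingredients are borrowed. Instanton $A_\infty$-categories go back to Fukaya [Fu], and large shearing perturbations to Floer and Braam–Donaldson [BD]. Approximation by shears is used by Zentner [Ze]. The two-arc algebra is that of Kotelskiy–Watson–Zibrowius [KWZ]. Section 5 is modelled on Morse complex sequences [HR] and arrow sliding [HRW].

## 2. Background

Complexes are ungraded unless a grading is mentioned. The coefficient of $y$ in $f(x)$ is written $f(x,y)$.

### 2.1 Instanton homology

We allow a tangle to carry a 1-manifold $\omega$, with boundary on the tangle, representing $w_2$. An earring includes such an arc. When $\bar T\cup T'$ satisfies the non-integral condition of [KM], for example when it has an earring, let $C(T,T')$ be its instanton complex and $I(T,T')$ the homology. We use the following from [KM].

**(I1) Families of metrics** [KM, §§2–5]. A polytope of possibly broken metrics on a cobordism defines a map. Its commutator with $d$ is the sum of the maps of the facets. A facet broken along a non-integral hypersurface contributes a composite. On a closed pair $(W,S)$,
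$$\operatorname{ind}=8\kappa-\tfrac32(\chi(W)+\sigma(W))+\chi(S)+\tfrac12 S\cdot S.\tag{2.1}$$
For a fixed cobordism and fixed limits, the index mod 4 and the number $8\kappa-\operatorname{ind}$ do not depend on the connection.

**(I2) The skein triangle** [KM, §§6–7]. For an unoriented skein triple of non-integral links there are maps $f,j,k$, counting solutions of index $0,-1,-2$ on one, two and three successive saddles. They satisfy
$$df+fd=0,\qquad dj+jd=ff,\qquad dk+kd=fj+jf+N,\tag{2.2}$$
with $N\simeq1$. Hence $(j,f)$ is a quasi-isomorphism from $\operatorname{Cone}(f)$ to the third complex.

We need the shape of the proof. The map $j$ uses an interval of metrics. One end splits off, along an unknot, a pair $(S^4,\mathbb{RP}^2)$ with $S\cdot S=2$. This piece has no reducibles, so the circle of gluing parameters excludes any contribution.

The map $k$ uses a pentagon. Two edges give $fj$ and $jf$, and two are of the $\mathbb{RP}^2$ type. The fifth is broken along a two-component unlink, whose flat connections form an interval. The one-dimensional moduli space of the inner piece maps properly, with degree one, to the open interval. So this edge contributes the map $N$ of the product cobordism with a metric broken along the same sphere.

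**(I3) Unlinks** [KM, §8]. We have $I^\natural(U_1)=\mathbb F$ and $I^\natural(U_2)=\mathbb F^2$. Merge and split are the maps of reduced Khovanov homology. In particular both are nonzero, and their composite on $I^\natural(U_2)$ is a nonzero nilpotent of degree 2.

### 2.2 Arcs and rational tangles

A *straight arc* is the image of a primitive segment of the lattice $(\pi\mathbb Z)^2$. An *elementary triangle* is the image of a lattice triangle of least area. Two of its sides are called *adjacent*.

Diffeomorphisms of the marked sphere act on $P$ linearly about one puncture $q$. Adding arcs $\omega$ in a collar changes signs of meridians, and so acts by lattice translations. Together these give all orientation-preserving affine symmetries of the lattice.

The trivial tangle has a straight arc as character variety [HHK1]. So each straight arc $a$ is the character variety of a rational tangle $T_a$. Here $\omega$ is empty if $a$ avoids $q$, and joins the two strands otherwise.

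Transporting the standard skein triple by these symmetries gives a skein triple for every elementary triangle. Orient $P$ so that the saddle maps go counterclockwise from side to side.

Let $p$ be the puncture opposite $q$, and let $r,s$ be the other two. Triangulate $P$ by its four edges and the two diagonals from $p$ to $q$. We label the sides of each of the four triangles $(a,b,c)$, counterclockwise, with $c$ the diagonal.

### 2.3 The wrapped category

We take $\mathcal W$ closed under cones and summands, and use its description by gluing triangles [HKK, §3]. A functor from $\mathcal W$ to a split-closed pretriangulated category is given by:

* an object for each of the six arcs;
* for each triangle, a closed morphism $a\to b$ and an equivalence $\operatorname{Cone}(a\to b)\simeq c$.

Homotopic data give isomorphic functors. The category $\mathcal W$ is smooth. So every functor from $\mathcal W$ to complexes with finite-dimensional homology is $\hom(Y,-)$ for an object $Y$, unique up to isomorphism [TV, Lemma 2.8].

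Morphisms between disjoint arcs are clockwise chords around the punctures. Two adjacent arcs span the algebra $\mathcal B$ of [KWZ], which has no differential or higher products. It is generated by two chords $S$ at the common endpoint and two loops $D$ at the other endpoints, with $SD=DS=0$. The cone of either $S$ is the third side of an elementary triangle. The element $H=D+S^2$ is central.

Let $\mathcal W_0$ be the twisted complexes on the edges $e=pr$ and $e'=ps$. This category is $\mathbb F[H]$-linear and contains all straight arcs avoiding $q$. By centrality and induction over elementary triangles, $H$ acts on each such arc as the sum of its two end loops. Put
$$F_a=\operatorname{Cone}(H:a\to a).$$
Let $\chi$ be the composite $F_a\to a\to F_a$. For adjacent $a,a'$, the group $HF(a,a')$ is free over $\mathbb F[H]$ on $S$, and
$$HF(F_a,F_{a'})=\langle S,S\chi\rangle,\qquad HF(F_a,F_a)=\mathbb F[u,\chi]/(u^2,\chi^2),\quad u=S^2.\tag{2.3}$$

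### 2.4 Bounding cochains

We use the combinatorial form of immersed Floer theory; see [Ab], [AJ] and [CHKK, Appendix]. Let $L$ be a closed immersed curve. A *corner* $(v\to v')$ is an ordered pair of branches at a double point. A *polygon* is an orientation-preserving immersed disc in $P^*$ with convex vertices. Corner types are read clockwise along its boundary.

Let $\beta$ be a set of corners, with at most one at each double point. It is a *bounding cochain* if the following conditions hold. They give the Maurer–Cartan equation with zero potential.

* No polygon on $L$ has all its corners in $\beta$.
* For every corner $z$, there is a finite even number of polygons on $L$ with one marked corner of type $z$ and all others in $\beta$.

For a transverse arc $\ell$, the complex $CF((L,\beta),\ell)$ is generated by $L\cap\ell$. The coefficient $\partial(x,y)$ counts polygons on the left of the segment of $\ell$ from $x$ to $y$, with remaining sides on $L$ and remaining corners in $\beta$.

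To describe the corresponding functor on $\mathcal W$, foliate each triangle by arcs $c_t$, $0\le t<1$, from $p$ to $q$, with $c_0=c$ and $c_t\to a\cup b$. The leaves form a circle. Two of them are *singular*: they pass through $r$ or $s$. For generic $L$, the complex changes with the leaf by the usual invariance maps.

* **Singular leaf.** The complex on a nearby leaf is the cone of the chord map between the complexes of the two edges.
* **Double point.** The map is $1+\nu$. Here $\nu=(v\to v')$ if this corner lies in $\beta$ and its quadrants meet the leaf through the double point. Otherwise $\nu=0$.
* **Tangency.** A pair $x_0,y_0$ with $d(x_0,y_0)=1$ is *cancelled*. Writing $w$ for the other generators, the mutually inverse equivalences are
$$\mathsf i(w)=w+d(w,y_0)x_0;\qquad \mathsf p(w)=w,\quad \mathsf p(x_0)=0,\quad \mathsf p(y_0)=dx_0+y_0.$$
The smaller complex has differential $d(x,y)+d(x,y_0)d(x_0,y)$.

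These are data as in §2.3, and they determine $(L,\beta)$ as an object of $\mathcal W$.

## 3. The gluing theorem

### 3.1 Tangles as modules

Given a disc with boundary punctures and a tangle on each side, form the four-dimensional pair
$$\big(\text{disc}\times(S^2,4\text{ points})\big)\ \cup\ \bigsqcup_i(\text{side}_i\times T_i).\tag{3.1}$$
Its ends are the links $\bar T_i\cup T_{i+1}$. Degenerating the disc stretches hypersurfaces $\bar T_i\cup T_j$. Choose metrics and generic perturbations over the associahedra by induction, extending those prescribed on the facets. This is possible because the spaces of choices are contractible.

If at most one side lacks an earring, every end and every stretched hypersurface is non-integral. By (I1) we obtain:

* an $A_\infty$-category $\mathcal G$, with objects $Z=T^\natural$ for $T$ with empty $\omega$, and morphism complexes $C(Z,Z')$;
* for every tangle $T$, a $\mathcal G$-module $\mathcal Y_T=C(-,T)$.

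Capping an end by $Z\times[0,1]$ turns the pair of pants into a product cobordism. This gives cohomological units. Let $\mathcal M$ be the category of $\mathcal G$-modules. By the Yoneda lemma, $\operatorname{Hom}(\mathcal Y_Z,\mathcal Y_T)=I(Z,T)$.

A tangle cobordism $T\to T'$ gives a module map: insert it in (3.1) at a marked point of the last side. A cobordism between objects of $\mathcal G$ gives a morphism of $\mathcal G$. By the composition law, this morphism acts on each $I(-,T)$ as the induced cobordism map.

**Lemma 3.1.** *For a skein triple $T_0,T_1,T_2$ we have $\operatorname{Cone}(\mathcal Y_{T_0}\to\mathcal Y_{T_1})\simeq\mathcal Y_{T_2}$. On each $Z$ this equivalence is the map $(j,f)$.*

*Proof.* Insert the two saddles at two marked points of the last side. The parameter spaces are again associahedra. On the facet where the two points collide, choose metrics broken along the sphere that splits off $\mathbb{RP}^2$. This facet contributes nothing, by the dimension count in (I2). The other facets give the equation of a module null-homotopy of the composite, whose linear term is $j$. The resulting map from the cone is a quasi-isomorphism on each $Z$ by (I2). ∎

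Write $E_a=T_a^\natural$. Resolving crossings shows that every $\mathcal Y_Z$ is an iterated cone of modules of crossingless tangles. A split circle can be removed with the skein triple of a kink. Hence $E_e$ and $E_{e'}$ generate all objects of $\mathcal G$.

Resolving a crossing between the earring and its strand gives $T$ in both ways, with a local arc $\omega$ that is trivial as bundle data. This is the *earring triangle*
$$T\xrightarrow{\,h\,}T\longrightarrow T^\natural\longrightarrow T.\tag{3.2}$$

By Lemma 3.1 and §2.3 there is a functor $\Phi:\mathcal W\to\mathcal M$ with $\Phi(a)=\mathcal Y_{T_a}$ for the six arcs of the triangulation. The functor $X\mapsto\Phi(X)(Z)$ has finite-dimensional homology, so it is corepresented by an object $\Lambda Z$:
$$HF(\Lambda Z,X)=\operatorname{Hom}(\mathcal Y_Z,\Phi X).\tag{3.3}$$
Thus $\Lambda$ is a left adjoint of $\Phi$ on perfect modules, and in particular it is exact. The isomorphism class of $\Lambda(T^\natural)$ is an invariant of $T$.

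### 3.2 Full faithfulness

**Proposition 3.2.** *$\Lambda$ is fully faithful, and it sends $E_e,E_{e'}$ to $F_e,F_{e'}$.*

*Proof.* **Step 1: the edges.** By (I3), $I(E_e,T_a)$ has dimension 2 for $a=e$, and dimension 1 for the four arcs of the triangulation sharing an endpoint with $e$. It vanishes for the opposite edge, where there are no flat connections.

An exact triangle of vector spaces is determined up to isomorphism by its dimensions. Over $\mathbb F$ there is only one way to identify two lines. So a functor with these dimensions is determined by the gluing at $e$. Each of the two triangles at $e$ distinguishes a line in the two-dimensional space, namely the kernel of its outgoing map. There are two isomorphism classes, according to whether these lines agree.

By (I3), merge followed by split is an endomorphism of $E_e$ acting on $I(E_e,T_e)$ as a nonzero nilpotent. It preserves both lines, so they agree. The same argument applies to $F_e$ and its endomorphism $u$. Hence $\Lambda E_e\cong F_e$, and likewise for $e'$.

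**Step 2: the neighbours of $e$.** Let $a$ avoid $q$ and be adjacent to $e$, and suppose $\Lambda E_a\cong F_a$. The saddles $E_e\to E_a$ and $E_a\to E_e$ act nontrivially on $I(-,T_e)$ by (I3). In contrast, $S\chi$ acts as zero on $HF(-,e)$, because every morphism from $F_a$ or $F_e$ to $e$ factors through the projection of the cone. By (2.3), each saddle therefore maps to $S$ or to $S(1+\chi)$.

Since $1+\chi$ is invertible, taking cones gives $\Lambda E_{a'}\cong F_{a'}$ for $a'=\operatorname{Cone}(S:e\to a)$. Starting from $e'$, we get this for two successive arcs $a_1,a_2$. The arc $a_1$ joins $r$ to $s$ and crosses one of the diagonals once. The arc $a_2$ joins $p$ to $s$ and crosses the edge $rq$ once.

**Step 3: the class $\chi$.** Let $a$ be $a_1$ or $a_2$, and let $\ell$ be the arc of the triangulation just named. Then $\bar T_a\cup T_\ell$ is a Hopf link with $\omega$ joining its components. It is non-integral and has one nondegenerate flat connection. So
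$$\dim I(T_a,T_\ell)=1,\qquad \dim I(E_a,T_\ell)=\dim HF(F_a,\ell)=2.$$
The earring triangle is therefore a short exact sequence. The cobordism $\tilde\chi:E_a\to T_a\to E_a$ from (3.2) acts on $I(E_a,T_\ell)$ as a nonzero nilpotent.

Give $\mathcal W$ a $\mathbb Z/2$-grading for a moment. The two generators of $HF(F_a,\ell)$ have opposite parity, so the even nilpotent $u$ acts on them as zero. Hence $\Lambda\tilde\chi\equiv\chi$ modulo $u$.

The composite of the two saddles in Step 2 maps to $u$ times a unit. By (2.3), both maps
$$I(E_a,E_a)\to HF(F_a,F_a),\qquad I(E_e,E_a)\to HF(F_e,F_a)$$
are surjective. By (3.2) and (I3), their sources have dimensions at most 4 and 2. So both are isomorphisms.

**Step 4: generation.** Since $E_e,E_a$ generate, $\Lambda$ is an isomorphism on $I(Z,E_a)$ for all $Z$ and for $a=a_1,a_2$. Since $E_{a_1},E_{a_2}$ also generate, it is an isomorphism on every $I(Z,Z')$. ∎

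**Corollary 3.3.** $HF(\Lambda T^\natural,\Lambda T'^\natural)\cong I^\natural(\bar T\cup T')^{\oplus2}$.

*Proof.* The left side is the instanton homology of $K=\bar T\cup T'$ with two neighbouring earrings. By (3.2), it suffices to show that $h$ acts as zero on $I^\natural(K)$.

Choose a ball containing the first earring, the site of the second, and another short arc of $K$. This writes $K^\natural$ as $\bar E_a\cup T''$, and we may take $a=a_1$. Then $h$ acts through an element of $I(E_a,E_a)=\mathbb F[\tilde u,\tilde\chi]/(\tilde u^2,\tilde\chi^2)$, where $\tilde u$ is the composite of the two saddles.

The element $\tilde u$ has even degree. The element $\tilde\chi$ has odd degree, since the two generators of $I(E_a,T_\ell)$ come from one Morse–Bott circle. The three maps of a skein triangle have odd total degree by (2.2). So $h$ is even, and is a combination of $1$ and $\tilde u$.

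These two elements act independently on $I(E_a,T_a)$. But $h$ acts there as zero, because $\dim I(E_a,E_a)=4=2\dim I(E_a,T_a)$. Hence $h=0$. ∎

### 3.3 Tangles without an earring

**Proposition 3.4.** *For every $T$ with empty $\omega$ there is $X(T)\in\mathcal W$ with $\Phi X(T)\cong\mathcal Y_T$. For $T=T_a$ one can take $X(T)=a$.*

*Proof.* Let $\mathcal C\subset\mathcal W$ be the thick subcategory generated by $F_e\oplus F_{e'}=\mathcal B/H$. Proposition 3.2 identifies $\mathcal M$ with $\mathcal C$-modules, and $\Phi X$ with the restriction of $\hom(-,X)$ to $\mathcal C$.

By [DG, Theorem 2.1], this restriction inverts derived $H$-adic completion and is fully faithful on complete modules. So the iterated cones of $\Phi e$ and $\Phi e'$ form the category of twisted complexes over $\hat{\mathcal B}=\mathcal B\otimes_{\mathbb F[H]}\mathbb F[[H]]$, and $\Phi|_{\mathcal W_0}$ is extension of scalars. By Lemma 3.1, every $\mathcal Y_T$ lies in this category.

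*Rational tangles.* Suppose the claim holds for adjacent arcs $a,a'$. The saddle $\mathcal Y_{T_a}\to\mathcal Y_{T_{a'}}$ is $g(H)S$ for a power series $g$. Evaluated on $E_a$ it is nonzero, and its one-dimensional target is killed by $H$. So $g$ is a unit, and the claim follows for the third side. Induction over the Farey tessellation reaches all rational tangles.

*General tangles.* Put $\mathbb K=\mathbb F((H))$. Then
$$\hat{\mathcal B}[H^{-1}]=\mathbb K\times M_2(\mathbb K)\times\mathbb K.$$
After inverting $H$, a twisted complex is classified by three ranks. The arcs $e,e'$ have ranks $(1,1,0)$ and $(0,1,1)$, so the sum of the ranks is always even. Cones of $S$, $S^2$ and $D$ have ranks $(1,0,1)$, $(2,0,0)$, $(0,0,2)$ and $(0,2,0)$. Thus some $A\in\mathcal W_0$ has the same ranks as $\mathcal Y_T$.

Clearing denominators gives a map $\Phi A\to\mathcal Y_T$ whose cone is killed by some $H^n$. That cone is a summand of the cone of $H^n$ on itself, so it is $\Phi Y$ for some $Y\in\mathcal C$. Hence $\mathcal Y_T$ is the cone of a map $\Phi Y\to\Phi A$. By the Yoneda lemma, this map comes from a map $Y\to A$. Let $X(T)$ be its cone. ∎

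By (3.3), Corollary 3.3 and Proposition 3.4, the Theorem reduces to one statement.

**Proposition 3.5.** *Let $Z=T^\natural$ have a regular perturbation, with curve $L$. Then $\Lambda Z\cong(L,\beta)$ for some bounding cochain $\beta$.*

The rest of the paper proves this.

## 4. Sweeping the pillowcase

### 4.1 Leaves and energy

Normalize area on $P$ so that an elementary triangle has area 1. The area form is $\frac2{\pi^2}d\gamma\wedge d\theta$. Normalize the Chern–Simons functional so that its drop is $8\kappa$.

In each triangle $(a,b,c)$ choose oriented affine coordinates with vertices $(0,0),(\pi,0),(\pi,\pi)$. Then $a$ is horizontal and $b$ is vertical. Take the leaves to be
$$c_t=\{\theta=\gamma-g_t(\gamma)\},$$
with $g_t$ odd and $2\pi$-periodic. We require $g_0=0$ and $g_t'(0)<1$, and that $g_t<\gamma$ and $\partial_tg_t>0$ on $(0,\pi)$. We also require $c_t\to a\cup b$ smoothly away from the punctures as $t\to1$.

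The leaf $c_t$ is the character variety of $T_c$ with a shearing perturbation along a curve parallel to the boundary sphere ([HK, Theorem E], [Sm, §2]). On flat connections the perturbation is a function $G_t(\gamma)$.

On abelian connections, our Chern–Simons functional has variation $\pm\frac4{\pi^2}\int\dot A\wedge dA$. So the meridian of the perturbation curve has holonomy $e^{m\mathbf k}$ with $G_t'=\pm4m/\pi^2$. This shifts $\theta$ by $\pm2m$. Hence
$$G_t'=\pm\tfrac2{\pi^2}\,g_t.\tag{4.1}$$
We determine the sign below.

Write $C(\ell)$ for the instanton complex of $Z$ glued to the tangle of a leaf or edge $\ell$. Its generators are $L\cap\ell$. They are nondegenerate when the intersection is transverse.

The *energy* of a connection on a cobordism is $8\kappa$, plus the values of the perturbations at the incoming limits, minus the value at the outgoing limit. By (I1), each matrix entry of each of our maps has a well-defined energy. Energy is additive under composition.

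On the cobordisms (3.1) we keep the perturbation of each tangle constant along its side. The perturbing 2-form $V$ then satisfies $V\wedge V=0$, so the energy of a solution is a positive multiple of $\|F_A+V\|^2$. Thus **nonzero entries have nonnegative energy**. The auxiliary perturbations needed for transversality introduce an arbitrarily small error. We choose them last, with error smaller than the finitely many gaps that occur below.

For $x,y\in L\cap\ell$, take any path from $x$ to $y$ and set
$$\operatorname{gr}(x,y)=\text{index}\bmod 4,\qquad \delta(x,y)=\text{energy}-\text{index}.$$
Both are additive. A nonzero entry of index $n$ has $\operatorname{gr}=n$ and energy $\delta+n$. Since generators are critical points,
$$\tfrac d{dt}\delta(x,y)=\dot G_t(x)-\dot G_t(y).\tag{4.2}$$

### 4.2 The energy of a triangle is its area

Apply (3.1) to sides labelled by $Z$ and by consecutive members of the cycle $a,b,c_t$.

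Two distinct arcs of this cycle meet only at a puncture, with different tangent lines. The corresponding end is an unknot with a single critical point, which is reducible and independent of $t$. It is nondegenerate: in the Mayer–Vietoris sequence, the two tangles give the complexifications of the two tangent lines, which are transverse. Use this point as the limit at that end.

Triangles, quadrilaterals and pentagons then define maps $f_{ab},f_{bc},f_{ca}$ and $j_a,j_b,j_c$ and $k_a,k_b$. A single subscript indicates the source. At $t=0$, capping the unknot ends recovers the maps of (I2). The map $f_{ab}$ does not depend on $t$.

**Lemma 4.1.** *These maps satisfy (2.2). In particular,*
$$dk_a+k_ad=f_{ca}j_a+j_bf_{ab}+N_a,\qquad dk_b+k_bd=j_cf_{bc}+f_{ab}j_b+N_b,\tag{4.3}$$
*where $N_a,N_b$ have all diagonal entries equal to 1. The map*
$$\psi_t=(j_a,f_{bc}):\operatorname{Cone}(f_{ab})\to C(c_t)$$
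*is homotopic to $\psi_0$ followed by continuation.*

*Proof.* We check that each step of (I2) survives as $t$ varies.

The reducible limits stay nondegenerate, so all indices are unchanged. A nonconstant trajectory on an unknot end runs from the unique critical point to itself. It carries index at least 4, so, like a bubble, it cannot occur in our moduli spaces.

The $\mathbb{RP}^2$ pieces still have no reducibles, since a reduction would orient the singular surface. Their facets are excluded by the gluing parameter, also in one-parameter families.

The only remaining inner pieces occur at vertices of the pentagon. They have sides $(\ell,\ell',\ell)$ and may carry reducibles. Their two unknot ends correspond to the same puncture, so the perturbation values cancel. Hence $\kappa\ge0$ on them, and the index bounds are those for $t=0$.

On the fifth edge, the unlink $\bar T_a\cup T_a$ (or $\bar T_b\cup T_b$) and the outer piece do not depend on $t$. Fix a generic irreducible flat connection on the unlink, and consider the inner solutions with this limit as $t$ varies. They form a 1-manifold. It has no end at a broken metric, because both pieces would be irreducible and the gluing parameter excludes this. So the mod 2 degree is independent of $t$, and it equals 1. This proves (2.2).

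We have $N=1+dK+Kd$, where $K$ counts solutions on the product cobordism. Nonzero entries of $d$ have positive energy, while diagonal entries of $N$ have energy zero. So $N(x,x)=1$.

Finally, vary the perturbation along the side $c$, from $c_\tau$ at its beginning to $c_t$ at its end, for $0\le\tau\le t$. The same compactness statements give the asserted homotopy. ∎

**Lemma 4.2.** *The diagonal entries of the products in (4.3) have energy $w_t$ equal to the area bounded by $a$, $b$ and $c_t$. Moreover:*

**(A)** *When a leaf moves to the left of its oriented segment from $x$ to $y$, the number $\delta(x,y)$ decreases by the area that the segment sweeps.*

*Proof.* Three successive saddles form the connected sum of $\mathbb{RP}^2$ with a saddle followed by its reverse. Closing up gives a surface in $S^1\times S^3$ with $\chi=-3$ and $S\cdot S=2$. By (2.1), $\operatorname{ind}=8\kappa-2$. The products in (4.3) have index $-1$, so $8\kappa=1$. The ends $bc$ and $ca$ lie at $\gamma=\pi$ and $\gamma=0$. Therefore
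$$w_t=1+G_t(\pi)-G_t(0)=1\pm\tfrac2{\pi^2}\int_0^\pi g_t\,d\gamma .$$

Lemma 4.1 used only that the three arcs meet at their vertices, with different tangents. So it also applies to shears that move $c$ outward through $\{\gamma<\theta<2\pi\}$, a region of area 3. If the sign were $+$, such a shear would make $w_t<0$. All diagonal entries of the products in (4.3) would vanish. This contradicts $N_a(x,x)=1$ for any $Z$ whose curve meets $a$.

So the sign in (4.1) is $-$. This gives the formula for $w_t$, and (A) follows from (4.2). ∎

### 4.3 General position and singular leaves

We may move $L$ by a small ambient isotopy realized by perturbations in a collar. This does not affect Proposition 3.5. Each Hamiltonian $\cos(m\gamma+n\theta)$ generates a shear. By Fourier expansion and the Lie–Trotter formula, compositions of shears approximate any small Hamiltonian isotopy smoothly.

So we may assume that $L$ meets the triangulation transversely, away from its double points. We may also assume that it has finitely many tangencies with leaves, all quadratic, and that tangencies and double points lie on distinct leaves.

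For $t$ near 1, each $x\in L\cap(a\cup b)$ has one neighbour $x_t\in L\cap c_t$, and these are all the points of $L\cap c_t$. We say that $x$ and $x_t$ *lie over* $x$. The energy of each entry of the maps above converges as $t\to1$, since its derivative is bounded by a multiple of the rate at which area is swept.

Moving $L$ by a Hamiltonian $G$ changes the limiting energy of an entry between generators over $x$ and $y$ at the rate $\pm(G(x)-G(y))$. After further small shears we may therefore assume:

> If two generators lie over different points, the limiting energy of any entry between them is not an integer.

**Lemma 4.3.** *Identify $x$ with $x_t$. For $t$ near 1, $\psi_t$ is the identity plus entries with $\operatorname{gr}=0$ and positive limiting $\delta$. If $x,y$ lie on the same edge, then $\operatorname{gr}(x_t,y_t)=\operatorname{gr}(x,y)$ and $\delta(x_t,y_t)\to\delta(x,y)$.*

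*Proof.* There is $\epsilon>0$ such that, for $t$ near 1, every nonzero entry between generators over different points has energy greater than $\epsilon$. Take $t$ with $w_t<\epsilon/2$.

Consider the $(x,x)$ entry of (4.3). Each nonzero product has total energy $w_t$, so its intermediate generator lies over $x$. Since $d(x,x)=0$, only one product can survive. Thus
$$j_a(x,x_t)f_{ca}(x_t,x)=1\quad(x\in a),\qquad f_{bc}(x,x_t)j_c(x_t,x)=1\quad(x\in b).$$
So $\psi_t(x,x_t)=1$, and the energy of this entry tends to zero. The remaining statements follow from additivity of energy and index. ∎

At a quadratic tangency, the Chern–Simons functional reduces locally to a function of one variable. The two nearby generators are an adjacent local maximum $x_0$ and local minimum $y_0$. Hence:

**(B)** *$\operatorname{gr}(x_0,y_0)=1$, and $\delta(x_0,y_0)+1$ decreases to zero at the tangency.*

By (A), the small bigon lies to the left of the segment from $x_0$ to $y_0$.

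### 4.4 Systems

Choose a finite set of leaves, called *events*. It must contain the singular leaves, the tangencies, the double points, and all zeros of $\delta(x,y)$ and $\delta(x,y)+1$ for $x\ne y$. These zeros are finite in number by (A).

On an interval $J$ between consecutive events, a *slide* is an elementary matrix $1+(x\to y)$ with $\operatorname{gr}(x,y)=0$ and $\delta(x,y)>0$ on $J$. Its energy is $\delta(x,y)$.

A *system* assigns to each interval a differential at each end, and a product $g_J$ of slides conjugating one to the other. Every nonzero entry of a differential must have $\operatorname{gr}=1$ and positive energy $\delta+1$ at the adjacent event. The only exception is that $d(x_0,y_0)=1$ at a tangency. The differentials on the two sides of an event are related as follows.

* **Tangency.** They are related by cancellation.
* **Double point.** They are conjugate by $1+\nu$. Order the branches $v,v'$ so that $\delta(v,v')$ has a local maximum there. Then either $\nu=0$, or $\nu=(v\to v')$ with $\operatorname{gr}=0$ and $\delta>0$ at the event.
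* **Singular leaf.** They have the same blocks on each of the two edges. An entry between the two edges vanishes if its energy decreases toward the leaf. By (A), this says that each side is a cone as in §2.3.
* **Any other event.** They are equal.

As in §2.4, a system determines an object of $\mathcal W$.

**Proposition 4.4.** *$\Lambda Z$ is the object of a system.*

*Proof.* By definition, $\Lambda Z$ is determined by the maps $f_{ab}$ and $\psi_0$. By Lemma 4.1, we may use $\psi_t$ and continuation maps instead. Lemma 4.3 says that $\psi_t$ is a product of slides for $t$ near 1. The cone differential is conjugate by $\psi_t$ to that of $C(c_t)$, so it has the required positivity. This handles the singular leaves.

Fix any other leaf $\ell$, and take leaves close to it on both sides. Consider their differentials, the two continuation maps, and the homotopies showing that these are inverse. As the leaves approach $\ell$, the error in the energy inequality tends to zero, so entries of negative limiting energy vanish. Solutions with energy tending to zero converge to constant trajectories. So a nonzero entry of zero limiting energy joins generators converging to the same critical point.

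The parts of zero limiting energy therefore form a homotopy equivalence by themselves. If $\ell$ is not a tangency, this forces continuation to be the identity plus entries of positive energy. If $\ell$ is a tangency, it forces $d(x_0,y_0)=1$, and continuation is homotopic to cancellation followed by the identity plus entries of positive energy.

Such unipotent matrices are products of slides. Cover the remaining compact set of leaves by finitely many of these neighbourhoods, with the required events among their centres. This gives a system, with every $\nu=0$. ∎

## 5. From systems to bounding cochains

### 5.1 Normal form

**Lemma 5.1.** *Every system has the same object as a system with all $g_J=1$ that satisfies:*

**(N)** *At a tangency, for $w\ne x_0,y_0$, the entries $d(w,y_0)$ and $d(x_0,w)$ vanish whenever their energy decreases toward the tangency.*

*Proof.* We first describe how to restore (N). An offending entry $d(w,y_0)$ is removed by conjugating with the slide $w\to x_0$. An offending entry $d(x_0,w)$ is removed with the slide $y_0\to w$. These slides induce the identity on the cancelled complex and create no other offending entry. We absorb them into $g_J$. By (B), each has the same energy at the tangency as the entry it removes, and its energy increases away from the tangency. Begin by arranging (N) in this way.

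Energy is strictly monotone on each interval. Define the *height* of a slide to be its energy at the uphill end. There are finitely many heights. The slides of height at least $h$ generate a normal subgroup of the group generated by all slides on $J$, and so do those of height greater than $h$.

Suppose all slides present have height at least $h$. Factor each unipotent matrix $g_J$ so that each slide stands on the side of its uphill end. Push these slides, one at a time, into their uphill events. A slide $\sigma$ has positive energy there, so conjugation by it preserves positivity of the differentials. There are four cases.

1. **Singular leaf, with the ends of $\sigma$ on different edges.** Then $\sigma$ goes from the source of the cone to its target. It changes the chord map by a null-homotopic map, and we discard it.
2. **Double point, with $\sigma$ joining the two branches.** Then $\sigma$ is $v\to v'$, and we absorb it into $\nu$.
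3. **Tangency, with $\sigma$ involving $x_0$ or $y_0$.** Up to homotopy, replace $\sigma$ by $\mathsf p\sigma\mathsf i$ on the other side. Each off-diagonal term is the product of the entry of $\sigma$ with a positive-energy entry of a differential. So it has energy greater than $h$ at the event.
4. **Otherwise.** The slide passes through the event and its energy continues to increase. At a double point, commuting it with $1+\nu$ may add a slide of still greater energy.

All slides produced have height greater than $h$. By normality, this remains true after commuting them past the slides not yet pushed.

Any new violation of (N) has energy at least $h$ at its tangency. Restoring (N) thus introduces only slides of height greater than $h$. The least height has increased, so the process terminates. ∎

In this normal form, $d$ is constant on each interval. Define $\beta$ at each double point by
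$$(v\to v')\in\beta\iff\nu\ne0,\qquad (v'\to v)\in\beta\iff d(v',v)=1 .$$
The entry $d(v',v)$ is the same on both sides. The gradings prevent both conditions from holding.

### 5.2 The differential counts polygons

**Lemma 5.2.** *On each leaf, the polygons defining $\partial$ for this $\beta$ are finite in number. Each has $\operatorname{gr}(x,y)=1$, and $\partial=d$.*

*Proof.* Draw the leaves vertically. Consider an entry $(x,y)$ on an interval $J$. After a half turn, we may assume $x$ is above $y$. Its polygons lie to the right of the leaf, and its energy decreases to the right. Let $J'$ be the next interval, with differential $d'$. We show that $d$ and the polygons obey the same recursion at the event between $J$ and $J'$.

**Singular or ordinary event.** If a puncture lies between $x$ and $y$, then $d(x,y)=0$ and there are no polygons. Otherwise $d(x,y)=d'(x,y)$, and polygons correspond by moving their vertical side.

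**A pair is born.** On $J'$ the point $x_0$ is below $y_0$. Cancellation gives
$$d(x,y)=d'(x,y)+d'(x,y_0)d'(x_0,y).$$
By (N), the product vanishes unless the tangency is between $x$ and $y$. As the vertical side of a polygon advances, it either passes the tangency or meets the polygon's boundary there. In the second case the polygon splits in two. These are the two terms.

**A pair dies.** On $J$ the point $x_0$ is above $y_0$.

* If $x$ and $y$ both survive, then (N) gives $d(x,y)=d'(x,y)$, and polygons correspond directly.
* We have $d(x_0,y_0)=1$, and the only polygon is the small bigon.
* For $y$ below and $x$ above the tangency, (N) gives $d(x_0,y)=d(x,y_0)=0$. There are no such polygons, since the boundary would turn into the interior.
* For $y$ below the tangency, $d^2(x_0,y)=0$ and (N) give
$$d(y_0,y)=\sum_{w\text{ above}}d(x_0,w)\,d(w,y).$$
The boundary of a polygon from $y_0$ to $y$ rounds the tangency to $x_0$. Cut the polygon upward from $x_0$ to the first boundary point $w$, and add the small bigon to the right-hand piece. This gives polygons from $x_0$ to $w$ and from $w$ to $y$. The operation is reversible, because the second polygon always contains the small bigon next to its vertical side.
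* The entry $(x,x_0)$, with $x$ above the tangency, is symmetric to the last case.

**A double point.** By (A), $v$ is below $v'$ on $J$. Regard $\nu$ as 0 or 1. For $x,y\notin\{v,v'\}$,
$$d(v,y)=d'(v,y)+\nu\,d'(v',y),\qquad d(x,v')=d'(x,v')+\nu\,d'(x,v).$$
The second terms count polygons that turn at the corner $(v\to v')$. The entry $d(v',v)$ counts the small triangle, by the definition of $\beta$. The other entries are unchanged, and no other convex turn is possible.

**Energy bound.** Applied to one polygon, these operations terminate in small bigons and triangles. Indeed, each reduces the number of points where the part of the boundary on $L$ meets event leaves. Reversing the operations, and using (A), (B) and Lemma 4.3, shows that every polygon has $\operatorname{gr}(x,y)=1$ and energy at least its area. Each corner in $\beta$ adds a positive amount to the difference.

**Induction.** Define the *depth* of an entry to be its energy at the downhill end of its interval. There are finitely many depths. If the depth is nonpositive, then $d$ vanishes and there are no polygons, except for the cancelling pair and its bigon.

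In each product above, the energies of the factors at the event add up to the depth of $(x,y)$. A factor of nonpositive energy there vanishes and has no polygons. Otherwise each factor has smaller depth. An entry continued to $J'$ also has smaller depth. Induction on depth proves finiteness and $\partial=d$. ∎

### 5.3 The Maurer–Cartan equation

**Lemma 5.3.** *$\beta$ is a bounding cochain.*

*Proof.* Suppose a polygon on $L$ has all corners in $\beta$. Cutting it along a generic leaf gives polygons from $x$ to $y$ and from $y$ to $x$. Then $\operatorname{gr}(x,y)=\operatorname{gr}(y,x)=1$, which is impossible mod 4.

Now mark a corner at a double point between intervals $J$ and $J'$.

A corner of type $(v'\to v)$ occupies the left or right quadrant. Cutting off its tip identifies these polygons with those counted by $d(v,v')$ and by $d'(v,v')$. If $\nu=0$, these entries agree. If $\nu\ne0$, both vanish by grading. So the total is even.

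A corner of type $(v\to v')$ occupies the upper or lower quadrant. Cut along the leaf from the corner to the first boundary point $w$. This is a bijection onto pairs of polygons, one from $v'$ to $w$ and one from $w$ to $v$. The corresponding entries are the same on $J$ and $J'$. So the count is
$$\sum_w d(v',w)\,d(w,v)=d^2(v',v)=0 .$$
All these sets of polygons are finite by Lemma 5.2. ∎

*Proof of Proposition 3.5 and the Theorem.* By Proposition 4.4 and Lemma 5.1, $\Lambda Z$ is the object of a system in normal form. By Lemmas 5.2 and 5.3, its complexes and transition maps are exactly those of $(L,\beta)$ in §2.4. Hence $\mathcal L(T)\cong\Lambda(T^\natural)$, which proves Proposition 3.5 and part 1. Part 3 is Corollary 3.3. Parts 2 and 4 follow from (3.3) and Proposition 3.4. ∎
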